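\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\En}{\mathcal E}
\newcommand{\nn}{\mathsf n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Nonvanishing criteria for Ceresa cycles of superelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give two numerical criteria for the nonvanishing of the Ceresa cycle in a one-parameter family of cyclic covers of $\PP^1$, one modulo rational and one modulo algebraic equivalence. They depend only on the way the branch points collide, and require no knowledge of the monodromy group.

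We deduce that the Ceresa cycle has infinite order in the Griffiths group for every non-hyperelliptic cyclic cover of prime degree $p\geq 17$ that is not defined over $\overline{\Q}$. The bound improves to $p\geq 7$ for the curves $y^p=f(x)$ with $f$ squarefree. It also improves to $p\geq7$ for the very general cover with prescribed exponents, where it is optimal. Finally, a non-hyperelliptic cyclic cover of odd degree that is not defined over $\overline{\Q}$ and has torsion Ceresa class in the Chow group has degree $3$ and genus $3$ or $4$.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq 2$, embedded in its Jacobian $J$ by means of a degree-$1$ divisor proportional to the canonical class. Write $\kappa(C)\in \mathrm{CH}_1(J)_\Q$ for the class of the Ceresa cycle $[C]-(-1)^*[C]$, and $\bar\kappa(C)$ for its class modulo algebraic equivalence. Both are zero for hyperelliptic curves, and both are nonzero for a very general curve of genus $g\geq 3$ \cite{Ce}.

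Laga and Shnidman \cite{LS} gave criteria under which automorphisms force these classes to vanish, and found non-hyperelliptic families of cyclic covers of $\PP^1$ to which the criteria apply. They asked what the components of the vanishing loci in $\M_g$ look like, and which automorphism strata these loci contain when $g>3$. We study both questions for cyclic covers of $\PP^1$, in every genus.

\subsection{Nonvanishing in the Griffiths group}
Let $N\geq 3$ be odd, and let $a_1,\dots,a_n$ be nonzero elements of $\Z/N$ which generate it and have sum zero. A \emph{cyclic cover of degree $N$ and type $(a_1,\dots,a_n)$} is the smooth projective model of
\[ y^N=(x-b_1)^{a_1}\cdots(x-b_n)^{a_n}, \]
where the $b_i$ are distinct. We call it \emph{transcendental} if some cross-ratio of the $b_i$ is transcendental. This holds whenever the curve cannot be defined over $\overline{\Q}$. Covers of type $(a,a,-a,-a)$ are hyperelliptic, because $y$ can then be chosen of degree $2$.

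\begin{theorem}\label{thm:main}
Let $C$ be a transcendental, non-hyperelliptic cyclic cover of prime degree $p$ with $n$ branch points. Then $\bar\kappa(C)\neq 0$ in each of the following cases:
\begin{enumerate}[$(i)$]
\item $p\geq 17$;
\item $p\geq 11$ and $n\geq 12$;
\item $p\geq 7$, and either $n\leq 5$ or the cover is $y^p=f(x)$ with $f$ squarefree.
\end{enumerate}
\end{theorem}

For instance, the theorem applies to $y^7=x(x-1)(x-\pi)$. Its point is that it covers every transcendental curve, however special its Jacobian may be: the vanishing locus of $\bar\kappa$ contains no positive-dimensional family of such covers. For the full families we obtain the exact threshold.

\begin{theorem}\label{thm:strata}
Let $p\geq 7$ be prime and $n\geq 4$. For every type not of the form $(a,a,-a,-a)$, the very general cyclic cover of degree $p$ and of that type has $\bar\kappa(C)\neq0$.
\end{theorem}

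This fails for $p=3$ and for $p=5$, by \cite[Theorem 1.3 and Example 3.8]{LS}.

\subsection{Nonvanishing in the Chow group}
Modulo rational equivalence we can treat all odd degrees.

\begin{theorem}\label{thm:chow}
Let $C$ be a transcendental, non-hyperelliptic cyclic cover of odd degree $N$. If $\kappa(C)=0$, then $N=3$ and the type is $\pm(1,1,1,1,2)$ or $(1,1,1,2,2,2)$. In particular $C$ has genus $3$ or $4$.
\end{theorem}

Both exceptions occur. The first type is that of Picard curves, which contains the one-parameter families of \cite[Theorem 1.4]{LS}. The second contains the genus $4$ family of Qiu and Zhang \cite{QZ}; see Example \ref{ex}.

\subsection{Nonvanishing criteria}\label{sec:criteria}
Let $U$ be a smooth affine curve with completion $B$, and consider a family $(C_t)_{t\in U}$ of cyclic covers of a fixed type whose branch points define a nonconstant map $B\to\overline{\M}_{0,n}$. For $b\in B\setminus U$, let $T_b$ be the dual tree of the stable pointed curve at $b$. Each edge $e$ has a length $\ell_e$, the thickness of the corresponding node. It divides the marked points into a set $S_e$ of size $s_e\geq2$ and a complement of size $t_e\geq2$.

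Call $e$ \emph{split} if $\sum_{i\in S_e}a_i=0$. Call a vertex \emph{split} if it carries no marked point and all its edges are split. Viewing $T_b$ as an electrical network, let $R(x)$ be the effective resistance between a point $x$ and the set of non-split vertices. Writing $d_v$ for the valency of $v$, and summing over all the trees $T_b$, put
\begin{equation}\label{eq:h}
\lambda=\sum_{e\text{ split}}\ell_e,\qquad
\rho=\sum_{v\text{ split}}(d_v-2)R(v),\qquad
h=\sum_e \frac{(s_e-1)(t_e-1)}{n-1}\,\ell_e-\frac{\lambda}{2}-\frac{3\rho}{2}.
\end{equation}
Split vertices have $d_v\geq3$ by stability, so $\rho\geq0$.

\begin{theorem}\label{thm:criteria}
In this setting:
\begin{enumerate}[$(A)$]
\item if $\kappa(C_t)=0$ for all $t\in U$, then $h=0$;
\item if $N=p\geq 7$ is prime and $\bar\kappa(C_t)=0$ for all $t\in U$, then $(p-5)h\leq 6\rho$.
\end{enumerate}
\end{theorem}

The number $h$ is the geometric height of an isotypic component of the Ceresa cycle, which explains $(A)$. A height cannot by itself detect algebraic equivalence, since algebraically trivial cycles often have positive height. For $(B)$ we twist the height by an operator $\Omega$, the average of $I\otimes I$ over the Hodge group, where $I$ is the complex structure on $\HH_1(C,\R)$. Algebraic triviality forces the twisted height to be a definite proportion of the untwisted one. On the other hand, the differential form whose integral should compute the twisted height vanishes identically. Only contributions of the degenerate fibers remain, and we bound them by $\rho$.

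\subsection{Earlier work and scope}
The height of the Ceresa cycle, with its correction terms on dual graphs, was computed by Zhang \cite{Zh}; see also Hain and Reed \cite{HR}. Our \S\ref{sec:height} is an equivariant version of that computation, carried out with the twisted $1$-form used by Morita \cite{Mo} and Kawazumi \cite{Ka}. We work topologically because $\Omega$ is not known to be algebraic.

Collino and Pirola \cite{CP} and Pirola and Zucconi \cite{PZ} prove nonvanishing on subvarieties of $\M_g$ of large dimension by infinitesimal methods. Individual Fermat curves are treated by Harris \cite{Ha}, Bloch \cite{Bl} and Otsubo \cite{Ot}. Recent nonvanishing results in families are due to Gao and Zhang \cite{GZ}, Bhatnagar, Devadas, D'Nelly-Warady and Srinivasan \cite{BDDS}, and Shnidman and Sweeting \cite{SS}. Deng's family \cite{De} shows that the Ceresa normal function can be torsion on a small subvariety even when the Hodge group is as large as possible.

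Our method needs a nonconstant family, so it says nothing about an individual curve over $\overline{\Q}$. For $p\in\{7,11,13\}$ it leaves open the proper subfamilies of the types not listed in Theorem \ref{thm:main}. We also do not decide whether $\bar\kappa$ can vanish for non-hyperelliptic curves of arbitrarily large genus.

\subsection{Structure of paper}
In \S\ref{sec:background} we recall the Hodge theory we need and make some calculations on trees. Parts $(A)$ and $(B)$ of Theorem \ref{thm:criteria} are proved in \S\ref{sec:height} and \S\ref{sec:griffiths}. In \S\ref{sec:proofs} we bound $h$ from below and deduce Theorems \ref{thm:main}--\ref{thm:chow}.

\section{Notation and background}\label{sec:background}

\subsection{The class of the Ceresa cycle}\label{sec:class}
Let $f\colon X\to U$ be a family as in \S\ref{sec:criteria}. A finite base change multiplies $h$ and $\rho$ by its degree, and shrinking $U$ does not change them. We use both operations freely.

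Let $H$ be the local system $\HH_1(C_t,\R)$. The symbol $\la\ ,\ \ra$ denotes its intersection form, and also the induced bilinear forms on complexified tensor powers. Write $H_\C=\bigoplus_{k\in\Z/N}H_k$, where $\zeta\in\mu_N$ acts on $H_k$ by $\zeta^k$. Then $H_0=0$, the space $H_k$ is dual to $H_{-k}$, and $\dim H_k=n-2$ when $k$ is a unit.

The relative Jacobian is the torus bundle $H/H_\Z$, so it carries a tautological closed $H$-valued $1$-form. Let $\alpha$ be $1/N$ times its pullback under $x\mapsto Nx-(\text{a fiber of }C_t\to\PP^1)$. This is a closed $\mu_N$-equivariant $1$-form on $X$ which represents the identity of $H$ on every fiber. Integrating along the fibers, we define
\[ \nu=[f_*(\alpha\otimes\alpha\otimes\alpha)]\in\HH^1(U,H^{\otimes3}), \]
where $\otimes$ means wedge product on forms and tensor product on coefficients. The class $\nu$ is alternating and $\mu_N$-invariant.

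By Poincar\'e duality on the fibers, $\nu$ is a nonzero multiple of the component in $\HH^1(U,\bigwedge^3H)$ of the cycle class of the relative Ceresa cycle. This component is the cohomology class of its normal function \cite[\S8.2]{Vo}. In particular,
\begin{equation}\label{eq:torsion}
\kappa(C_t)=0\text{ for all }t\quad\Longrightarrow\quad\nu=0.
\end{equation}

For a polarized real variation of Hodge structure $V$ on $U$, the image $\HH^1_{\rm par}(U,V)$ of $\HH^1_c$ in $\HH^1$ is a Hodge structure, functorial in $V$ and polarized by the cup product $(\ ,\ )$. The class $\nu$ lies in $\HH^1_{\rm par}$ and is a Hodge class, since it comes from an algebraic cycle. These facts are due to Zucker \cite{Zu}. Taking square roots, we obtain:
\begin{equation}\label{eq:HR}
\begin{gathered}
(\nu,A\nu)\text{ has the same weak sign for all flat Hodge endomorphisms}\\
A\text{ of }H^{\otimes3}\text{ that are positive semidefinite for the Hodge metric.}
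\end{gathered}
\end{equation}

\subsection{The Hodge group}
Let $G\subset\mathrm{Sp}(H)$ be the Hodge group of a very general fiber, and $\mathfrak g$ its real Lie algebra. The group $G$ is connected and reductive, and commutes with $\mu_N$. After a base change it contains the monodromy group, by a theorem of Deligne (see \cite{An}). The complex structures of the fibers lie in a single orbit $D$ of $G(\R)^+$, which is closed in the Siegel space.

Each $I\in D$ belongs to both $G(\R)$ and $\mathfrak g$. Conjugation by $I$ is an inner Cartan involution, so the simple ideals of $\mathfrak g$ are absolutely simple and stable under transposition for the Hodge metric of $I$. The group $K=\{\gamma\in G(\C):\bar\gamma=I^{-1}\gamma I\}$ is a compact real form of $G$ and preserves that metric. Let $\Av$ denote the average over the conjugates $I'=\gamma I\gamma^{-1}$, $\gamma\in K$, and put
\[ \Omega=\Av(I'\otimes I'). \]
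This is the projection of $I\otimes I$ to the $G$-invariants of $\mathrm{End}(H\otimes H)$. Hence $\Omega$ does not depend on $I\in D$, and is a flat real Hodge endomorphism. It preserves each $H_k\otimes H_l$. Being an average of unitary involutions, it satisfies $-1\leq\Omega\leq1$. Write $\Omega_{ij}$ for its action on the $i$th and $j$th factors of $H^{\otimes3}$.

\begin{lemma}\label{lem:level}
If $\bar\kappa(C_t)=0$ for all $t$, then $(\Omega_{12}+\Omega_{13}+\Omega_{23})\nu=\nu$.
\end{lemma}
\begin{proof}
Let $M\subset\bigwedge^3H$ be the subvariation whose very general fiber is the largest rational sub-Hodge structure of type $(-2,-1)+(-1,-2)$. At a very general $t$, algebraically trivial cycles have Abel--Jacobi image in the intermediate Jacobian of $M_t$. So the normal function induced in $\bigwedge^3H/M$ is torsion at uncountably many points, and is therefore a torsion section. Thus $\nu\in\HH^1(U,M)$.

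The operator $I\otimes I$ equals $-1$ on a product of two vectors of the same Hodge type, and $+1$ on a product of vectors of opposite types. Its sum over the three pairs of factors is therefore the identity on $M$. Since $M$ is $G$-stable, the same holds for each $I'$, and we average.
\end{proof}

The next lemma is a simple case of Schmid's $\mathrm{SL}_2$-orbit theorem. Suppose that the monodromy around $b\in B\setminus U$ is unipotent, with logarithm $\nn\neq0$. Complete $\nn$ to an $\mathfrak{sl}_2$-triple $(\nn^+,Y,\nn)$ in $\mathfrak g$. As $\nn^2=0$, the eigenspaces of $Y$ give a decomposition $H=H^-\oplus H^0\oplus H^+$, with $H^-=\operatorname{im}\nn$ and $H^-\oplus H^0=\ker\nn$.

\begin{lemma}\label{lem:sl2}
Some $I\in D$ preserves $H^0$ and equals $\pm(\nn-\nn^+)$ on $H^-\oplus H^+$.
\end{lemma}
\begin{proof}
By the nilpotent orbit theorem \cite{Sch}, the Hodge filtration near $b$ is $F(z)=e^{z\nn}\Psi(e^{2\pi iz})$ with $\Psi$ holomorphic at $0$. As $y\to\infty$, the points
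\[ y^{Y/2}F(iy)=e^{i\nn}y^{Y/2}\Psi(e^{-2\pi y}) \]
of $D$ converge to the direct sum of the limit Hodge filtration on $H^0\simeq\ker\nn/\operatorname{im}\nn$ and the subspace $e^{i\nn}H^+_\C$. This is a point of the Siegel space, hence of $D$, and its complex structure has the stated form.
\end{proof}

\subsection{Potential theory on trees}\label{sec:trees}
Fix $b$. In this subsection $\lambda$ and $\rho$ denote the contributions of $T=T_b$ alone. Let $T^0\subset T$ be the union of the open split edges and the split vertices. Let $g(x,y)$ be its Green function with Dirichlet boundary conditions, so that $g(x,x)=R(x)$. Orient the edges, and let $\Pi(x,y)$ be the kernel of the orthogonal projection onto the flows on $T^0$ that are conserved at split vertices. For $x\neq y$ we have $\Pi=-\partial_x\partial_yg$.

Let $e$ be a split edge of length $\ell$, oriented from the end $v$ on the side of $S_e$ to the other end $v'$. Let $r$ and $r'$ be the resistances from $v$ and $v'$ to the non-split vertices in $T\setminus e$, and put $L_e=r+\ell+r'$. At distance $x$ from $v$, put $z=(r+x)/L_e$. For $x\leq y$ on $e$ we then have
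\begin{equation}\label{eq:edge}
g(x,y)=L_e\,z(x)(1-z(y)),\qquad \Pi(x,y)=1/L_e,\qquad R'=1-2z.
\end{equation}
If $v$ is split, then $q_{v,e}=r/L_e$ is the share of a unit current from $v$ to the boundary that leaves along $e$. Hence $\sum_{e\ni v}q_{v,e}=1$.

A split edge is \emph{inner} if both its ends are split, and \emph{terminal} otherwise.

\begin{lemma}\label{lem:tree}
We have $\rho=\int_{T^0}(6z(1-z)-1)$, and
\[ \int_{T^0}(R')^2=\frac{\lambda-2\rho}{3},\qquad 2\iint g\,\Pi^2=\frac{\lambda+\rho}{6}. \]
In the integral for $\rho$, an inner edge contributes at most $\ell_e/2$. A terminal edge contributes at most $\ell_e/8$, and at most $R(v)$ if it has a split end $v$.
\end{lemma}
\begin{proof}
By \eqref{eq:edge}, $(RR')'=1-6z(1-z)$. The outgoing derivatives of $R$ at a split vertex add up to $\sum_e(1-2q_{v,e})=d_v-2$. Integration gives the formula for $\rho$. The formula for $\int(R')^2$ follows, because $(R')^2=1-4z(1-z)$.

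Fix $y$, and put $u_0=g(\cdot,y)$ and $u_1=\partial_yg(\cdot,y)$. These are harmonic away from $y$ and zero on the boundary. So the flow $u_0u_1u_1'-\frac12u_1^2u_0'$ is conserved at split vertices, vanishes on the boundary, and has derivative $u_0(u_1')^2=g\,\Pi^2$. By \eqref{eq:edge}, its left and right limits at $y$ are $\frac12z^2(1-z)$ and $-\frac12z(1-z)^2$. Hence $2\int g\,\Pi^2dx=z(1-z)$, and we integrate over $y$.

Finally, $6z(1-z)-1\leq\frac12$. On a terminal edge we may suppose that $z$ runs from $0$ to $\theta=\ell_e/L_e$. The contribution is then $\ell_e(1-\theta)(2\theta-1)$, while $R=\ell_e(1-\theta)$ at the far end.
\end{proof}

\section{The height of the Ceresa cycle}\label{sec:height}

\subsection{A normal form at the boundary}\label{sec:normal}
Let $B^\circ$ be the complement in $B$ of small open discs around the points of $B\setminus U$, and let $X^\circ=f^{-1}(B^\circ)$. After a base change, the boundary component of $X^\circ$ at $b$ has the following equivariant description, obtained by lifting the Dehn twists of the marked sphere.

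The fiber $\Sigma$ is a union of subsurfaces $\Sigma_v$ and annuli, indexed by the vertices and edges of a metric graph $\Gamma_b$ with $\Gamma_b/\mu_N=T_b$. An edge above $e$ with stabilizer of order $m$ has integer length $\ell=\ell_e/m$. Its annulus has an angular coordinate $\phi\in\R/\Z$, and a smooth radial function $s$ which increases from $0$ to $\ell$ and is constant near both ends. We take $ds\wedge d\phi\geq0$. The boundary component is the mapping torus of the map $\tau$ which is the identity on each $\Sigma_v$ and sends $\phi$ to $\phi+s$ on each annulus.

Collapsing $\Sigma$ to $\Gamma_b$ turns $2$-forms into measures. The points of $\Gamma_b$ with trivial stabilizer are exactly those above $T^0$. They form $N$ copies of $T^0$, and we identify $T^0$ with one of them.

Represent the classes in $\HH^1(\Gamma_b,\R)\subset\HH^1(\Sigma,\R)$ by pullbacks of harmonic forms on the graph. On a $\mu_N$-stable complement, choose equivariantly closed representatives that are constant multiples of $d\phi$ on each annulus. The periods of a closed form around the annuli constitute a conserved flow on $\Gamma_b$, so the resulting space of forms is stable under $\tau$. It therefore defines a closed equivariant $H$-valued form $\alpha_\Sigma$ on the mapping torus. On the annulus above a point $x$ of an edge,
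\[ \alpha_\Sigma=\delta_x\,ds+\gamma_x\,d\phi, \]
where $\gamma_x\in H$ is the vanishing cycle and $\delta_x\in H$ is constant along the edge. By construction
\begin{equation}\label{eq:gram}
\nn\delta_x=\pm\gamma_x,\qquad\la\gamma_x,\gamma_y\ra=0,\qquad\la\delta_x,\gamma_y\ra=\widetilde\Pi(x,y).
\end{equation}
Here the sign is independent of $x$, and $\widetilde\Pi$ is the kernel of the projection onto harmonic forms on $\Gamma_b$.

The form $\alpha-\alpha_\Sigma$ is equivariant and exact on fibers, so it is exact because $H_0=0$. After changing $\alpha$ by an exact equivariant form, which does not affect $\nu$, we may assume that $\alpha=\alpha_\Sigma$ on a collar of the boundary.

Let $w$ be the $H\otimes H$-valued measure on $\Gamma_b$ defined by $\alpha_\Sigma\otimes\alpha_\Sigma$. Its values are monodromy invariant, and on edges its density is
\[ w_x=\delta_x\otimes\gamma_x-\gamma_x\otimes\delta_x. \]
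Call a tensor \emph{negligible} if it lies in $\operatorname{im}\nn\otimes\ker\nn+\ker\nn\otimes\operatorname{im}\nn$. Such tensors lie in $\nn(H\otimes H)$, so they and their images under flat endomorphisms are orthogonal to all invariant tensors.

The mass of $w$ at a vertex $v$ is the pairing given by integrating products of our representatives over $\Sigma_v$. It kills $\HH^1(\Gamma_b,\R)$, and on classes without periods around the annuli it is the cup product of the closed surface obtained by capping off $\Sigma_v$. So, up to a negligible tensor, this mass is the intersection bivector of that surface. In particular it is negligible at split vertices, where the genus is zero.

Let $k$ be a unit modulo $N$. A function or flow on $\Gamma_b$ that transforms by the $k$th character vanishes wherever the stabilizer is nontrivial, and such a flow is automatically conserved at non-split vertices. Potential theory for this character is thus the Dirichlet problem of \S\ref{sec:trees}. In particular, with superscripts denoting components,
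\begin{equation}\label{eq:gramk}
\la\delta_x^{-k},\gamma_y^{k}\ra=\Pi(x,y)/N\qquad(x,y\in T^0).
\end{equation}

\subsection{Boundary terms}
Let $V$ be a local system on $B^\circ$ with a flat symmetric pairing. Call a closed $V$-valued $2$-form on $X^\circ$ \emph{standard} if its integrals over fibers vanish, and if on each collar it comes from a form on $\Sigma$ which has invariant values and is a constant multiple of $ds\wedge d\phi$ on each annulus. For measures $m,m'$ of mass zero on $\Gamma_b$, put $\En_b(m,m')=\int\la u,m'\ra$, where $-u''=m$. We use the same notation for the measures attached to standard forms.

\begin{lemma}\label{lem:stokes}
There are signs $\epsilon,\epsilon'$, depending only on orientation conventions, such that for all standard $\beta,\beta'$
\[ \int_{X^\circ}\la\beta\wedge\beta'\ra=\epsilon'\bigl(f_*(\beta\otimes\alpha),f_*(\beta'\otimes\alpha)\bigr)+\epsilon\sum_b\En_b(\beta,\beta'). \]
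\end{lemma}
\begin{proof}
At $b$, let $u$ be a function on $\Gamma_b$ such that $u''$ is the measure of $\beta$. The forms $u'(s)\,d\phi$ on the annuli extend to a primitive $\eta_\Sigma$ of $\beta$ on $\Sigma$, because the equation for $u$ at $v$ is the condition imposed by Stokes' theorem on $\Sigma_v$. We have $\tau^*\eta_\Sigma=\eta_\Sigma+du$. Hence, if $t$ is the coordinate along the boundary circle, $\eta=\eta_\Sigma+d(tu)$ descends to a primitive of $\beta$ on the mapping torus. The only nonzero term of $\la\eta\wedge\beta'\ra$ is $\la u\,dt\wedge\beta'\ra$, whose integral is $\epsilon\En_b(\beta,\beta')$.

Extend these primitives to $X^\circ$ using a cutoff function, and put $\beta_c=\beta-d\eta$. This form vanishes near the boundary, so $[f_*(\beta\otimes\alpha)]$ is parabolic, and likewise for $\beta'$. By Stokes' theorem it remains to compute $\int\la\beta_c\wedge\beta'\ra$.

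The surface $B^\circ$ has no cohomology in degree $2$, and $\beta'$ is exact on fibers. By the Leray spectral sequence, $\beta'$ is cohomologous to the contraction of $\alpha$ with $f^*\xi$, for some closed $V\otimes H$-valued $1$-form $\xi$ on $B^\circ$. Since $\alpha$ represents the identity, $[\xi]=\pm[f_*(\beta'\otimes\alpha)]$. The projection formula finishes the proof.
\end{proof}

Put $\beta=\alpha\otimes\alpha$. Its component in $V=\bigoplus_{k+l\neq0}H_k\otimes H_l$ is standard. For a flat endomorphism $A$ of $V$, extended by zero, define
\[ q(A)=\epsilon\epsilon'N\,(\nu,(A\otimes1)\nu). \]
Lemma \ref{lem:stokes} says that
\begin{equation}\label{eq:q}
q(A)=\epsilon N\int_{X^\circ}\la\beta\wedge A\beta\ra-N\sum_b\En_b(w,Aw).
\end{equation}

\subsection{The height formula}
Let $P_{kl}$ be the projector onto $H_k\otimes H_l$.

\begin{proposition}\label{prop:height}
If $k$, $l$ and $k+l$ are units modulo $N$, then $q(P_{kl})=h$.
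\end{proposition}
\begin{proof}
The measure $P_{kl}w$ transforms by a faithful character, so its potential on each of the $N$ copies of $T^0$ is given by $g$. The vertices do not contribute. By \eqref{eq:gram} and \eqref{eq:gramk}, $\la w_x,P_{kl}w_y\ra=2\Pi(x,y)^2/N^2$. Lemma \ref{lem:tree} then gives
\begin{equation}\label{eq:G}
N\sum_b\En_b(w,P_{kl}w)=\frac{\lambda+\rho}{6}.
\end{equation}

For the integral in \eqref{eq:q}, put $\omega_k=\la\alpha^{-k}\wedge\alpha^k\ra$. Interchanging two $1$-forms shows that $\la\beta\wedge P_{kl}\beta\ra=-\omega_k\wedge\omega_l$. By \S\ref{sec:normal}, the invariant form $\omega_k$ defines a measure $\mu$ of mass $n-2$ on $T_b$ which is independent of the unit $k$. It has density $2/L_e$ on split edges, and vanishes on other edges and at split vertices. At a non-split vertex its mass is the dimension of the $k$th eigenspace in the homology of the curve above it. This is the number of marked points and non-split edges at the vertex, minus $2$.

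It follows that the mass lying on the $S_e$-side of a point of $e$ is
\[ F=s_e-1\quad(e\text{ not split}),\qquad F=s_e-1-R'=s_e-2+2z\quad(e\text{ split}). \]
Indeed, this function has the right derivative on edges and gives the right masses at non-split vertices. It gives mass zero at split vertices because $\sum_eq_{v,e}=1$.

By equivariance, $\alpha^{\pm k}$ and $\alpha^{\pm l}$ restrict to zero on the ramification locus. After subtracting exact forms, we may assume that they vanish near it. Let $\eta_i$ be an invariant closed $2$-form of fiber integral $1$, supported in a small neighbourhood of the locus above the $i$th branch point and coming from $\Sigma$ on the collars; a multiple of a Thom form will do. For $i\neq j$,
\[ \omega_k\wedge\omega_l=(\omega_k-(n-2)\eta_i)\wedge(\omega_l-(n-2)\eta_j). \]
The two factors are standard. They are also invariant, so the cup product term in Lemma \ref{lem:stokes} vanishes, as $H_0=0$. The edges above $e$ have total conductance $N/\ell_e$. Therefore
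\[ \epsilon N\int_{X^\circ}\la\beta\wedge P_{kl}\beta\ra=-\sum_e\int_e\bigl(F-(n-2)1_{i\in S_e}\bigr)\bigl(F-(n-2)1_{j\in S_e}\bigr). \]
Average over all pairs $i\neq j$. The right side becomes
\[ \sum_e\frac{(s_e-1)(t_e-1)}{n-1}\,\ell_e+\sum_{e\text{ split}}\int_e\Bigl(2\Bigl(\frac{2s_e}{n}-1\Bigr)R'-(R')^2\Bigr). \]
The branches at a split vertex contain $n$ marked points in total, so the terms linear in $R'$ add up to $\sum_v2(2-d_v)R(v)=-2\rho$. The quadratic terms give $-(\lambda-2\rho)/3$ by Lemma \ref{lem:tree}. Subtracting \eqref{eq:G}, we obtain \eqref{eq:h}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criteria}$(A)$]
Since $N$ is odd, we may take $k=l=1$ and apply \eqref{eq:torsion}.
\end{proof}

\begin{example}\label{ex}
We check the formula on the two exceptions in Theorem \ref{thm:chow}. In the Picard families of \cite[Theorem 1.4]{LS}, the four points of equal exponent stay fixed and the fifth moves. Every tree is then a single split edge with $\{s_e,t_e\}=\{2,3\}$, so $h=0$.

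Next consider $y^3=(x^3-1)/(x^3-t^3)$. The group $\mu_3^2$ acts on $H_\C$ through the four characters $(\pm1,\pm1)$, each with multiplicity $2$. So $\bigwedge^3H$ has no invariants, and $\kappa=0$ by \cite[Theorem 1.1]{LS}. The fibers $t=0,\infty$ each contribute $\frac45-\frac12=\frac3{10}$ to $h$. Each of the three fibers with $t^3=1$ is a star with three split edges of length $1$, and contributes $3(\frac35-\frac12)-\frac32\cdot\frac13=-\frac15$. Again $h=0$.
\end{example}

\section{The criterion in the Griffiths group}\label{sec:griffiths}

In this section $N=p\geq7$ is prime, and $k,l,m$ denote nonzero residues modulo $p$. We bound $q(A)$ from both sides, where
\[ A=\Omega\sum_{l\neq\pm k}P_{kl} \]
and the sum runs over ordered pairs $(k,l)$.

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
If $h>0$ and $\bar\kappa(C_t)=0$ for all $t$, then $q(A)\geq\frac13(p-1)(p-5)h$.
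\end{proposition}
\begin{proof}
For $k+l\neq0$ put $y_{kl}=q(\Omega P_{kl})$. Since $\nu$ is real and alternating, these numbers are real, and $y_{kl}=y_{lk}=y_{-k,-l}$. Take the $H_k\otimes H_l\otimes H_m$-component in Lemma \ref{lem:level} and pair it with $\nu$. By Proposition \ref{prop:height},
\begin{equation}\label{eq:triple}
y_{kl}+y_{lm}+y_{mk}=h\qquad\text{whenever }k+l+m=0.
\end{equation}
The operators $P=P_{kk}+P_{-k,-k}$ and $(1-\Omega)P$ are positive semidefinite, and $q(P)=2h>0$. So \eqref{eq:HR} gives $y_{kk}\leq h$, and \eqref{eq:triple} gives $y_{k,-2k}\geq0$.

We may therefore discard from $q(A)=\sum_{l\neq\pm k}y_{kl}$ the terms with $l=-2k$ or $k=-2l$. The remaining $(p-1)(p-5)$ terms correspond to the ordered triples of distinct nonzero residues with sum zero. By \eqref{eq:triple} their mean is $h/3$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
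For every family, $q(A)\leq2(p-1)\rho$.
\end{proposition}

Let $I'_{[k]}$ be the operator equal to $I'$ on $H_k\oplus H_{-k}$ and to zero on the other summands. It lies in $\mathfrak{sp}(H_\C)$, and
\[ A=\Av\sum_{[k]\neq[l]}I'_{[k]}\otimes I'_{[l]}, \]
where $[k]$ and $[l]$ run over residues up to sign. For $Z\in\mathfrak{sp}(H_\C)$ the form $\la\cdot,Z\cdot\ra$ is symmetric, so $\la\alpha\wedge Z\alpha\ra=0$. Consequently
\[ \la\beta\wedge(Z\otimes Z')\beta\ra=-\la\alpha\wedge Z\alpha\ra\wedge\la\alpha\wedge Z'\alpha\ra=0. \]
Thus the integral in \eqref{eq:q} vanishes. Computing the energy as for \eqref{eq:G}, we find
\begin{equation}\label{eq:local}
q(A)=-p^2\sum_b\iint_{T^0\times T^0}g(x,y)\la w_x,Aw_y\ra\,dx\,dy.
\end{equation}

Fix $b$ with $T^0\neq\emptyset$, so that $\nn\neq0$. We compute $\Av$ using the point $I$ of Lemma \ref{lem:sl2}. Replacing $\delta_x$ by its component in $H^+$ changes $w_x$ by a negligible tensor and preserves \eqref{eq:gram}. After this replacement $\delta_x=\pm I\gamma_x$, with a sign independent of $x$. The operators $Z=I'$ and $Z=I'_{[k]}$ satisfy $I^{-1}ZI=\bar Z$. Expanding $w_x$ and $w_y$, we deduce that
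\begin{equation}\label{eq:Phi}
\Phi_{xy}(Z):=\la w_x,(Z\otimes Z)w_y\ra=2|\la\gamma_x,Z\gamma_y\ra|^2+2|\la\gamma_x,Z\delta_y\ra|^2\geq0.
\end{equation}

\begin{lemma}\label{lem:diag}
If $x$ and $y$ lie on the same edge, then $\la w_x,Aw_y\ra\geq0$.
\end{lemma}
\begin{proof}
Let $(\gamma,\delta)$ and $(\gamma',\delta')$ be the components of $(\gamma_x,\delta_x)$ in the real summands $[k]$ and $[l]$. With $S(u,u')=\la u,I'u'\ra$, the corresponding term of $\la w_x,Aw_x\ra$ is
\[ \Av\bigl(S(\gamma,\gamma)S(\delta',\delta')+S(\delta,\delta)S(\gamma',\gamma')-2S(\gamma,\delta)S(\gamma',\delta')\bigr). \]
Both pairs span standard representations of our $\mathfrak{sl}_2\subset\mathfrak g$. The tensor $\Av(S\otimes S)$ is $\mathfrak g$-invariant, and an invariant pairing between the two symmetric squares is unique up to a scalar. This makes the three displayed terms, with their coefficients, equal. As $S(\delta',\delta')=\overline{S(\gamma',\gamma')}$, it suffices to prove that
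\[ c:=\Av\bigl(S(\gamma,\gamma)\overline{S(\gamma',\gamma')}\bigr)\geq0. \]

Write $S(\gamma,\gamma)=\Tr(I'n_\gamma)$, where $n_\gamma=\la\gamma,\cdot\ra\gamma\in\mathfrak{sp}(H)$. This element has weight $-2$ for $Y$, so it is orthogonal to the center of $\mathfrak g$. Let $\pi_i$ be the orthogonal projections onto the simple ideals $\mathfrak g_i$ of $\mathfrak g$. By Schur's lemma, $c$ is a combination with nonnegative coefficients of the Hilbert--Schmidt products of $\pi_in_\gamma$ and $\pi_in_{\gamma'}$.

Use $Z\mapsto\pm\nn^+Z$ to identify the weight $-2$ part of $\mathfrak{sp}(H)$ with the symmetric operators on $H^+$, choosing the sign so that $n_\gamma$ and $n_{\gamma'}$ become positive semidefinite. We claim that $\pi_i$ preserves positivity. This is a standard property of projections onto Jordan subalgebras (compare \cite{ES}), and we recall the argument. For $Z$ of weight $-2$ in $\mathfrak g_i$, and likewise $Z'$, the element
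\[ [[Z,\nn^+],Z']=Z\nn^+Z'+Z'\nn^+Z \]
again lies in $\mathfrak g_i$. So the weight $-2$ part of $\mathfrak g_i$ is closed under taking powers. It therefore contains the projector $E$ onto the negative eigenspaces of $\pi_in_\gamma$. Now $\Tr(E\,\pi_in_\gamma)=\Tr(E\,n_\gamma)\geq0$ forces $E=0$, which proves the claim. A product of two positive semidefinite operators has nonnegative trace, so $c\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Put $W(x,y)=\Av\sum_{[k]}\Phi_{xy}(I'_{[k]})$. This kernel is nonnegative, symmetric, and constant on products of edges. By \eqref{eq:Phi},
\[ -\la w_x,Aw_y\ra=W(x,y)-\Av\Phi_{xy}(I')\leq W(x,y). \]

We first bound the rows of $W$. For the Hodge metric, the families $(\gamma_y)$ and $(\delta_y)$ are orthogonal to each other, and each has the projection $\widetilde\Pi$ as its Gram kernel. Hence
\[ \int_{\Gamma_b}\bigl(|\la u,\gamma_y\ra|^2+|\la u,\delta_y\ra|^2\bigr)dy\leq\|u\|^2\qquad(u\in H_\C). \]
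For $u\in H_k$ the integrand is the same on all $p$ copies of $T^0$. So for $u\in H_k\oplus H_{-k}$, the integral over one copy is at most $2\|u\|^2/p$. Apply this to $u=I'_{[k]}\gamma_x$ and sum over $[k]$. Since $I'$ is unitary, \eqref{eq:gramk} gives, for $x\in e$,
\begin{equation}\label{eq:row}
\int_{T^0}W(x,y)\,dy\leq\frac4p\|\gamma_x\|^2=\frac{4(p-1)}{p^2L_e}.
\end{equation}

Let $g_{ee'}$ be the mean of $g(v,v')$ over the ends $v$ of $e$ and $v'$ of $e'$. For $e\neq e'$ this is also the mean of $g$ on $e\times e'$. The matrix $(g_{ee'})$ is positive semidefinite, so $g_{ee'}\leq\frac12(g_{ee}+g_{e'e'})$. As $g\geq0$, Lemma \ref{lem:diag} lets us discard the products $e\times e$ in \eqref{eq:local}. By \eqref{eq:row}, the contribution of $b$ to $q(A)$ is then at most
\[ 2(p-1)\sum_{e\text{ split}}\frac{2\ell_eg_{ee}}{L_e}. \]
In the notation of \eqref{eq:edge},
\begin{align*}
\frac{2\ell g_{ee}}{L_e}=\frac{4rr'\ell+(r+r')\ell^2}{2L_e^2}&\leq\frac{r(r'+\ell)^2+r'(r+\ell)^2}{2L_e^2}\\
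&=\frac{(1-q_{v,e})R(v)+(1-q_{v',e})R(v')}{2}.
\end{align*}
Summing over all edges of all trees gives $\frac12\sum_v(d_v-1)R(v)$. This is at most $\rho$, because $d_v\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criteria}$(B)$]
There is nothing to prove if $h\leq0$. Otherwise combine Propositions \ref{prop:lower} and \ref{prop:upper}.
\end{proof}

\section{Ceresa vanishing loci of cyclic covers}\label{sec:proofs}

\subsection{Lower bounds for the height}
Put $c_e=(s_e-1)(t_e-1)/(n-1)>0$. A connected component of $T_b^0$ with $m$ terminal edges divides the marked points into $m$ \emph{blocks}. The exponents in each block add up to zero, so each block has at least two elements. In particular, inner edges have $s_e,t_e\geq4$.

Write $\rho_0$ for the contribution of such a component to $\rho$. If $m=2$, the component is a single edge and $\rho_0=0$. In general, Lemma \ref{lem:tree} gives
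\begin{equation}\label{eq:rho}
\rho_0\leq\frac18\sum_{\rm terminal}\ell_e+\frac12\sum_{\rm inner}\ell_e.
\end{equation}
We also use Thomson's principle: $R(v)\leq\sum x_e^2\ell_e$ for every unit flow $(x_e)$ from $v$ to the boundary.

Individual trees can contribute negatively to $h$, as Example \ref{ex} shows, so we need a relation between different fibers. Let $\sigma_1,\dots,\sigma_n$ be signs with sum zero, and put $\sigma_e=\sum_{i\in S_e}\sigma_i$. Then
\begin{equation}\label{eq:relation}
\sum_e\Bigl(\frac{s_et_e}{n-1}-\sigma_e^2\Bigr)\ell_e=0.
\end{equation}
Indeed, let $\psi_i$ be the degree on $B$ of the $i$th cotangent line. By the usual relation on $\overline{\M}_{0,n}$, the total length of the edges separating $i$ from $j$ is $\psi_i+\psi_j$. Summing over pairs with weights $1$, and then with weights $\sigma_i\sigma_j$, gives $\sum s_et_e\ell_e=(n-1)\sum\psi_i$ and $\sum\sigma_e^2\ell_e=\sum\psi_i$.

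\begin{proposition}\label{prop:positive}
Suppose that the type is not $(a,a,-a,-a)$, and, if $N=3$, that it is neither $\pm(1,1,1,1,2)$ nor $(1,1,1,2,2,2)$. Then $h>\rho/2$.
\end{proposition}
\begin{proof}
Since $\M_{0,n}$ is affine, some tree has an edge. For $n\geq6$ it therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_e\bigl(c_e-\tfrac12\bigr)\ell_e>2\rho_0
\end{equation}
on every component of every $T_b^0$. We may first modify the $c_e$ by a multiple of \eqref{eq:relation}, provided that they all stay positive. Call the type \emph{paired} if the exponents can be arranged in pairs $\{a,-a\}$. In that case we take $\sigma_i$ to be an odd function of $a_i$, so that split edges with a side of size $2$ have $\sigma_e=0$.

\emph{Case $n\geq9$.} We have $c_e\geq\frac34$ on all edges and $c_e\geq\frac32$ on inner edges, strictly if $n\geq10$. So \eqref{eq:rho} gives \eqref{eq:goal} for $n\geq10$. For $n=9$ the inequality is still strict. This is clear if $m=2$, and otherwise some block has at least three elements, so its terminal edge has $c_e>\frac34$.

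\emph{Case $6\leq n\leq8$, not paired.} Here $m\leq3$ and $c_e\geq\frac35$, which settles $m=2$. If $m=3$, then $n\geq7$, all three edges have $c_e\geq\frac23$, and one has $c_e\geq1$. The flow $(\frac14,\frac14,\frac12)$ proves \eqref{eq:goal}.

\emph{Case $n=8$, paired.} Add $\frac1{27}$ times \eqref{eq:relation}. The edges with a side of size $2$ and $\sigma_e=\pm2$ are not split, and still have $c_e>0$. All other edges now have $c_e\geq\frac79$, and inner edges have $c_e>1$. If the component has no inner edge, use \eqref{eq:rho}. Otherwise it has two trivalent vertices. From each of them send $\frac13$ along each of its edges, and divide equally at the other vertex. This gives
\[ 2\rho_0\leq\frac5{18}\sum_{\rm terminal}\ell_e+\frac49\sum_{\rm inner}\ell_e, \]
and \eqref{eq:goal} follows.

\emph{Case $n=6$, paired.} We can choose the signs so that the three exponents of sign $+$ have nonzero sum. Indeed, suppose that their sum is zero. They are not all equal, by our hypothesis, so some value $a$ occurs exactly once. Exchanging the signs of $\pm a$ changes the sum to $-2a\neq0$. Now add $\frac1{10}$ times \eqref{eq:relation}. All $c_e$ remain positive. Split edges have $|\sigma_e|\leq1$, and hence $c_e\geq\frac{19}{25}>\frac34$. There are no inner edges, so \eqref{eq:rho} applies.

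\emph{Case $n=5$.} Here $\rho=0$, and $2h$ is the total length of the non-split edges. Suppose that all edges are split. If four of the points have a nonconstant cross-ratio, it takes the values $0,1,\infty$ on $B$. So each of their three divisions into pairs includes a pair of opposite exponents. As $N$ is odd, three exponents cannot be pairwise opposite, and hence the four exponents are $(a,a,a,-a)$. The fifth is then $-2a$. At most one of the five quadruples has constant cross-ratio. Applying the same argument to a second nonconstant quadruple gives $-2a=\pm a$. So $3a=0$, and we are in an excluded case.

\emph{Case $n=4$.} Again $\rho=0$. The three divisions into pairs have the same total length $\ell>0$. If $u$ of them are split, then $h=(1-u/2)\ell$. We have $u\geq2$ only for the type $(a,a,-a,-a)$.
\end{proof}

\begin{proposition}\label{prop:better}
If $n\geq12$, then $h>\rho$. If $N=p\geq7$ is prime and all but at most one of the exponents equal $1$, then $h>3\rho$.
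\end{proposition}
\begin{proof}
For $n\geq12$, we have $c_e\geq\frac9{11}>\frac12+\frac52\cdot\frac18$ on all edges, and $c_e\geq\frac{21}{11}>\frac12+\frac52\cdot\frac12$ on inner edges. The first claim follows from \eqref{eq:rho}.

For the second, Proposition \ref{prop:positive} allows us to assume that $\rho>0$. In any component, all blocks but at most one have at least $7$ elements. Hence $n\geq16$, and $c_e>\frac12$ for all $e$. It remains to show that $\sum(c_e-\frac12)\ell_e>\frac92\rho_0$ on each component with $m\geq3$.

Let $e_0$ be the terminal edge of a smallest block, and $v$ its split end. Two edge-disjoint paths lead from $v$ to the boundary and avoid $e_0$, so $R(v)\leq\frac14\sum_{e\neq e_0}\ell_e$. By Lemma \ref{lem:tree},
\[ \rho_0\leq\frac38\sum_{{\rm terminal},\ e\neq e_0}\ell_e+\frac34\sum_{\rm inner}\ell_e. \]
The sides of a terminal edge $e\neq e_0$ have at least $7$ and $9$ points, so $c_e\geq\frac{16}5>\frac12+\frac{27}{16}$. The sides of an inner edge have at least $9$ and $14$ points, so $c_e\geq\frac{52}{11}>\frac12+\frac{27}8$.
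\end{proof}

\subsection{Proofs of the main theorems}
For a fixed degree and type, the loci in $\M_{0,n}(\C)$ where $\kappa$ or $\bar\kappa$ vanishes are countable unions of closed subvarieties \cite[Lemmas 2.4 and 5.1]{LS}. They are stable under $\mathrm{Aut}(\C/\overline{\Q})$.

Suppose that one of these loci contains a point that is not algebraic, and let $Z$ be the closure of that point over $\overline{\Q}$. The locus contains every point of $Z(\C)$ that is generic over $\overline{\Q}$, and therefore all of $Z(\C)$. Since $\dim Z>0$, a curve in $Z$ provides, after base change, a family as in \S\ref{sec:criteria} on which the class in question vanishes identically.

\begin{proof}[Proof of Theorem \ref{thm:chow}]
The family just constructed has $h=0$, by Theorem \ref{thm:criteria}$(A)$. By Proposition \ref{prop:positive} its type is one of those excluded there, and the type $(a,a,-a,-a)$ is hyperelliptic.
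\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\bar\kappa(C)=0$, then Theorem \ref{thm:criteria}$(B)$ gives a family of the same type with $(p-5)h\leq6\rho$. In case $(i)$ this contradicts $h>\rho/2$, and in case $(ii)$ it contradicts $h>\rho$. In case $(iii)$ it contradicts $h>3\rho$. This last inequality is Proposition \ref{prop:better} when $f$ is squarefree. When $n\leq5$ it is Proposition \ref{prop:positive}, because then $\rho=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}]
It is enough to show that $\bar\kappa$ does not vanish on all of $\M_{0,n}$. A general complete intersection curve in $\overline{\M}_{0,n}$ avoids the boundary strata of codimension $2$. Each of its trees then has at most one edge, so $\rho=0$. Proposition \ref{prop:positive} gives $h>0$, and Theorem \ref{thm:criteria}$(B)$ shows that $\bar\kappa$ does not vanish identically on this curve.
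\end{proof}

\end{document}
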